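\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\bw{\operatorname{bw}}
\newcommand\cl{\operatorname{cl}}
\newcommand\co[1]{\overline{#1}}
\newcommand\bx[2]{\langle #1,#2\rangle}
\newcommand\T{\mathcal T}
\newcommand\K{\mathcal K}
\newcommand\LL{\mathcal L}
\newcommand\PP{\mathcal P}

\title{Branch-width of connectivity functions in single-exponential time with a near-linear number of oracle calls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for a connectivity function on $n$ elements given by an oracle, finds a branch-decomposition of width at most $k$ or determines that there is none, using $2^{O(k)}n\log^2 n$ oracle calls.
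Its running time is $2^{O(k)}(\gamma+n)n\log^2 n$, where $\gamma$ is the time of one call.
The best previous bound was $2^{O(k)}\gamma n^6\log n+2^{O(k^2)}\gamma n$, due to Korhonen and Oum [arXiv, 2026].
We also prove that every deterministic algorithm needs $\Omega(2^kn/(k\log n))$ oracle calls when $k\ge3$ and $n\ge 3k+2$, even for matroids given by the rank oracle.
Thus our number of calls is optimal up to the constant in the exponent and a polylogarithmic factor.
As a consequence, branch-width, carving-width, and rank-width of graphs can be computed exactly in time $2^{O(k)}n^{O(1)}$.
\end{abstract}

\section{Introduction}\label{sec:intro}
In 2026, Korhonen and Oum~\cite{KO} proved that computing the branch-width of a connectivity function is fixed-parameter tractable, answering a question of Hlin\v{e}n\'y~\cite{Hlineny}.
Their algorithm cuts the input into pieces with $2^{O(k)}$ elements and spends time $2^{O(k^2)}$ on each piece.
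They ended their paper by raising, among others, the following two questions.
\begin{enumerate}[label=\rm(\arabic*)]
\item Can instances with $2^{O(k)}$ elements be solved faster?
\item What unconditional lower bounds hold for the number of oracle calls?
\end{enumerate}
We answer both, with upper and lower bounds that nearly match for all sizes of the ground set.

Let $V$ be a finite set, and write $\co X=V-X$ for $X\subseteq V$.
A function $f\colon 2^V\to\mathbb Z$ is a \emph{connectivity function} if $f(\emptyset)=0$ and, for all $X,Y\subseteq V$,
\[ f(X)=f(\co X)\qquad\text{and}\qquad f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y). \]
We call $f(X)$ the \emph{order} of $X$.
A \emph{branch-decomposition} of $f$ is a tree with all degrees $1$ or $3$ whose leaves are identified with the elements of $V$.
Each edge divides $V$ into two sides, which are said to be \emph{displayed}.
The \emph{width} of the decomposition is the largest order of a displayed set, and the \emph{branch-width} $\bw(f)$ is the smallest possible width, or $0$ if $\abs V\le1$.
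These notions go back to Robertson and Seymour~\cite{RS}.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f$ be a connectivity function on a set of $n\ge2$ elements, given by an oracle that answers in time $\gamma$, and let $k\ge0$ be an integer.
There is a deterministic algorithm that returns a branch-decomposition of $f$ of width at most $k$ or correctly reports that $\bw(f)>k$.
It makes $2^{O(k)}n\log^2n$ oracle calls and runs in time $2^{O(k)}(\gamma+n)n\log^2n$.
\end{theorem}

For a matroid with ground set $E$ and rank function $r$, branch-width refers to the connectivity function $\lambda(X)=r(X)+r(E-X)-r(E)$.
So Theorem~\ref{thm:main} also holds for matroids given by the rank oracle.
Already in this case the number of calls is close to optimal.

\begin{theorem}\label{thm:lower}
Let $k\ge3$, $n\ge3k+2$, and $t=\lfloor n/(3k+2)\rfloor$.
Every deterministic algorithm that decides whether an $n$-element matroid has branch-width at most $k$ makes, in the worst case, at least
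\[ \frac{2^{k-4}\,t}{\log_2(t+1)}=\Omega\Bigl(\frac{2^kn}{k\log n}\Bigr) \]
calls to the rank oracle.
For connectivity functions given by an oracle, at least half as many calls are needed.
\end{theorem}

The first algorithms for general connectivity functions are due to Oum and Seymour, who gave a constant-factor approximation in time $2^{O(k)}\gamma n^{O(1)}$~\cite{OS06} and an exact algorithm with running time $\gamma n^{O(k)}$~\cite{OS07}.
The algorithm of Korhonen and Oum~\cite{KO} takes time $2^{O(k)}\gamma n^6\log n+2^{O(k^2)}\gamma n$, and its version for matroids takes time $2^{O(k)}\gamma n^{2.5}\log^2n+2^{O(k^2)}\gamma n$.
Theorem~\ref{thm:main} improves both bounds, in $k$ as well as in $n$.

Much work has been devoted to special cases.
For fixed $k$, linear-time algorithms are known for branch-width~\cite{BT} and carving-width~\cite{TSB} of graphs, and an almost-linear-time algorithm is known for rank-width~\cite{KS}; see also~\cite{HO,FK}.
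Choi, Korhonen, and Oum~\cite{CKO} recently obtained matrix multiplication time for matroids represented over a fixed finite field.
These algorithms remain faster than ours as functions of $n$.
As a function of $k$, however, the best bound that we know of in each of these cases is the $2^{O(k^2)}$ of~\cite{KO}.
(The recent single-exponential algorithms of Kaneda, Kobayashi, and Tamaki~\cite{KKT} are exponential in the number of vertices.)
Theorem~\ref{thm:main} gives $2^{O(k)}$ for all of them.
For example, a simple $n$-vertex graph of branch-width or carving-width at most $k$ has $O((k+1)n)$ edges, so these two parameters can be computed in time $2^{O(k)}n^2\log^2n$.

\paragraph{Outline of the algorithm.}
The proof of Theorem~\ref{thm:main} has two parts.

The first part is an algorithm with running time $2^{O(k)}\gamma n^{O(1)}$.
It searches for a tangle of order $k+1$, the obstruction to branch-width at most $k$, raising the order by one at a time as Grohe and Schweitzer~\cite{GS} do in time $n^{O(k)}$.
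Let $\T$ be a tangle of order $j$ and let $U$ be a set of order at most $j$ that is covered by boundedly many members of $\T$ and singletons.
We show that a single decision tree of depth $O(j)$ describes all extensions of $\T$ that point to $U$, and this lets us list them.
If $V$ itself has such a cover, then we obtain all extensions.
Otherwise we explore one canonical extension, and if that fails, the failure gives at most $n$ sets $U$ in which to look for the others.
Whenever this plan breaks down, we find a cut with two titanic sides, along which the instance can be split as in~\cite{KO}.
The case distinction was suggested by the robust tangles of Clark and Whittle~\cite{CW}.

The second part makes the number of oracle calls near-linear.
We insert the elements one at a time and maintain a shallow hierarchy of titanic sets, calling the first algorithm only on instances of size $2^{O(k)}$.
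The hierarchy and its potential function are adapted from Korhonen's dynamic treewidth data structure~\cite{Kdyn}.
The new difficulty is that one insertion can change the order of almost every set in the hierarchy.
We prove that, nevertheless, only $2^{O(k)}n\log^2n$ such changes occur in total.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects tools for titanic sets.
Sections~\ref{sec:tangles} and~\ref{sec:extend} deal with tangles, and Section~\ref{sec:single} completes the first part.
Section~\ref{sec:approx} finds a decomposition of width at most $5k$ with few oracle calls, and Section~\ref{sec:algorithm} deduces Theorem~\ref{thm:main}.
Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}
Throughout, $f$ is a connectivity function on $V$ and $n=\abs V\ge 2$.
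Logarithms are to the base $2$, and $X+v$ means $X\cup\{v\}$.
Replacing $\gamma$ by $\gamma+n$, we assume that $\gamma\ge n$, so that building a query costs no more than asking it.
All our time bounds have the form $\gamma t$, and then the number of oracle calls is $O(t)$.

The axioms imply that $f$ is nonnegative, that $f(X\cup Y)$ and $f(X\cap Y)$ are at most $f(X)+f(Y)$, and that $f$ is \emph{posimodular}, that is, $f(X)+f(Y)\ge f(X-Y)+f(Y-X)$.
Hence, given two intersecting sets $X$ and $Y$, we can replace $X$ by $X-Y$ or $Y$ by $Y-X$ without raising the order.
Repeating this makes the members of any family disjoint and preserves their union. We call this \emph{uncrossing} the family.

We also use the following standard fact.
If $m\ge2$ leaves of a tree of maximum degree at most $3$ are marked, then some edge has at least $m/3$ marked leaves on each side.
We call such an edge \emph{balanced}.

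For $P,Q\subseteq V$, the \emph{box} $\bx PQ$ is the family of all $X$ with $P\subseteq X\subseteq\co Q$.
The \emph{reverse} of $b=\bx PQ$ is $\co b=\bx QP$.
The intersection of two boxes is a box.
Let $f_{\min}(P,Q)$ be the least order of a set in $\bx PQ$, or $\infty$ if the box is empty.
The minimizers are closed under union and intersection.
By submodular function minimization~\cite{IFF,Schrijver}, we can compute $f_{\min}(P,Q)$ and the smallest and the largest minimizer in time $\gamma n^{O(1)}$.
The next lemma is a variant of \cite[Proposition~3.1]{KO}.

\begin{lemma}\label{lem:cover}
Given $U\subseteq V$, an integer $j\ge0$, and three boxes, we can find in time $2^{O(j)}\gamma n^{O(1)}$ three sets of order at most $j$, one in each box, whose union contains $U$, if such sets exist.
\end{lemma}
\begin{proof}
Let the boxes be $\bx{P_s}{Q_s}$ for $s=1,2,3$.
If $f_{\min}(P_s,Q_s)>j$ for some $s$, then there is no solution.
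Otherwise compute the three largest minimizers. If they cover $U$, we are done.
If they miss some $v\in U$, branch on the index $s$ for which $v$ is added to $P_s$.
This increases $f_{\min}(P_s,Q_s)$, so the search tree has depth at most $3j+1$.
\end{proof}

A nonempty set $A\subseteq V$ is \emph{titanic} if it has no partition into three possibly empty sets, each of order less than $f(A)$.
This depends only on the values of $f$ on subsets of $A$.
Singletons and nonempty sets of order $0$, including $V$, are titanic.
By Lemma~\ref{lem:cover}, applied to three copies of $\bx\emptyset{\co A}$, and uncrossing, we can test in time $2^{O(f(A))}\gamma n^{O(1)}$ whether $A$ is titanic and find a violating partition if it is not.

For a nonempty set $A$, let $f\lhd A$ be the connectivity function obtained by merging $A$ into a single element.
If $\PP$ is a partition of $A$ into nonempty sets, let $f[\PP]$ be obtained by merging each member of $\PP$, and also merging $\co A$ if it is nonempty.
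Functions obtained by merging can be evaluated in time $O(\gamma)$.
We use the following result, which strengthens a lemma of Geelen, Gerards, Robertson, and Whittle~\cite{GGRW03}.

\begin{proposition}[Korhonen and Oum {\cite[Proposition~2.4]{KO}}]\label{prop:merge}
Let $A\ne V$ be a titanic set, and suppose that $f(A)\le w$ or $\co A$ is titanic.
From a branch-decomposition of $f$ of width at most $w$, one of $f\lhd A$ of width at most $w$ can be computed in time $O(\gamma\abs V)$.
\end{proposition}

A \emph{titanic cut} is a pair $(A,\co A)$ of titanic sets with at least two elements each.
Decompositions of $f\lhd A$ and $f\lhd\co A$ can be glued at the two merged elements, so for every titanic cut we have
\begin{equation}\label{eq:cut}
\bw(f)=\max\{\bw(f\lhd A),\bw(f\lhd\co A)\}.
\end{equation}

The next lemma is the analogue for titanic sets of results of Korhonen~\cite{Klean,Kdyn} on well-linked sets in hypergraphs.

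\begin{lemma}\label{lem:coarsen}
Let $\PP$ be a given partition of a nonempty set $A$ into $m$ titanic sets.
In time $2^{O(f(A))}\gamma m^{O(1)}$ we can
\begin{enumerate}[label=\rm(\roman*)]
\item test whether $A$ is titanic and find a violating partition if it is not, and
\item partition $A$ into at most $3^{f(A)}$ titanic sets, each a union of members of $\PP$.
\end{enumerate}
\end{lemma}
\begin{proof}
We claim that if $A$ has a violating partition $(A_1,A_2,A_3)$, then it has one that splits no member of $\PP$.
Let $B\in\PP$. As $B$ is titanic, we may assume that $f(A_1\cap B)\ge f(B)$, and so $f(A_1\cup B)\le f(A_1)$.
For $s=2,3$, we have $f(A_s\cap B)\ge f(B)$ or $f(B-A_s)\ge f(B)$.
In the first case $f(A_s\cup B)\le f(A_s)$ by submodularity, and in the second $f(A_s-B)\le f(A_s)$ by posimodularity.
Replace the three sets accordingly and uncross them.
We get a violating partition that splits neither $B$ nor any member that was not split before. The claim follows by repetition.

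Thus for (i) it suffices to run the test in $f[\PP]$, which has at most $m+1$ elements.
For (ii), apply (i) recursively to the nonempty parts. The order drops at each level of the recursion.
\end{proof}

For disjoint sets $X$ and $Y$, let $I(X,Y)=f(X)+f(Y)-f(X\cup Y)$.
By submodularity, $I$ is nondecreasing in each argument. In particular,
\begin{equation}\label{eq:I}
0\le I(X,Y)\le I(Z,\co Z)=2f(Z)\qquad\text{whenever $X\subseteq Z\subseteq\co Y$.}
\end{equation}

\begin{lemma}\label{lem:order}
Every titanic set has order at most $2\bw(f)$.
\end{lemma}
\begin{proof}
Let $A$ be titanic, and take a decomposition of width $w=\bw(f)$. We may assume that $n\ge3$.
For a displayed set $X$, \eqref{eq:I} gives $f(A\cap X)+f(A-X)\le f(A)+2w$.
One of the two terms on the left is at least $f(A)$, so the other is at most $2w$.
Orient each edge away from a side $X$ with $f(A\cap X)\le2w$, choosing the singleton side if there is one.
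Some node has all its edges oriented towards it, and it is not a leaf.
Its three branches partition $A$ into sets of order at most $2w$, so $f(A)\le2w$.
\end{proof}

\section{Counting and completing tangles}\label{sec:tangles}
For $j\ge0$, a \emph{tangle of order $j$} is a family $\T$ of sets of order less than $j$ such that
\begin{enumerate}[label=\rm(T\arabic*)]
\item if $f(X)<j$, then $X\in\T$ or $\co X\in\T$,
\item no three members of $\T$, not necessarily distinct, cover $V$, and
\item $V-\{v\}\notin\T$ for all $v\in V$.
\end{enumerate}
The empty family is the only tangle of order $0$.
By (T1) and (T2), a set of order less than $j$ that is covered by two members of $\T$ belongs to $\T$.
For $i\le j$, the members of order less than $i$ form a tangle of order $i$, called a \emph{truncation} of $\T$.

\begin{theorem}[Robertson and Seymour~\cite{RS}; see also~\cite{GS}]\label{thm:duality}
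If every singleton has order at most $k$, then $\bw(f)\le k$ if and only if there is no tangle of order $k+1$.
\end{theorem}

It is well known that the number of tangles of a given order is linear in $n$; see~\cite{RS,GS}. We include a proof.

\begin{lemma}\label{lem:count}
For each $j$, there are at most $2n$ tangles of order $j$.
\end{lemma}
\begin{proof}
Let $g(X)=f(X)+\abs X\abs{\co X}/n^2$.
For each pair of distinct tangles of order $j$, choose a set that belongs to exactly one of them and minimizes $g$ subject to this.
Replacing it by its complement if necessary, we may assume that it avoids a fixed element $z$.
If $X$ is chosen, then neither $X$ nor $\co X$ is the union of two sets with $g$-value less than $g(X)$, since by (T2) one of these two sets would distinguish the same pair.

Suppose that two chosen sets $X$ and $Y$ with $g(X)\le g(Y)$ intersect and neither contains the other.
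Then the four \emph{corners} $X\cap Y$, $X-Y$, $Y-X$, and $\co{X\cup Y}$ are nonempty, and so the $g$-values of two opposite corners sum to strictly less than $g(X)+g(Y)$.
Each of $Y$ and $\co Y$ contains a corner with $g$-value at least $g(Y)$.
These two corners cannot be opposite, so their union is $X$ or $\co X$.
The other two corners then have $g$-value less than $g(X)$ and their union is $\co X$ or $X$, a contradiction.

So the chosen sets form a laminar family, and there are fewer than $2n$ of them.
A tangle of order $j$ is determined by the chosen sets that it does not contain.
By (T2) these form a chain that is closed upwards in the family, and such a chain is empty or determined by its smallest member.
\end{proof}

The following lemma is a relative form of the theorem of Oum and Seymour~\cite{OS07} on loose tangles.

\begin{lemma}\label{lem:loose}
Let $j\ge0$ and let $\LL$ be a family of sets of order at most $j$ with $V\notin\LL$. Suppose that
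\begin{enumerate}[label=\rm(\roman*)]
\item $\LL$ contains $\emptyset$ and all singletons of order at most $j$,
\item every set of order at most $j$ that is covered by two members of $\LL$ is in $\LL$, and
\item if $f(X)<j$, then $X\in\LL$ or $\co X\in\LL$.
\end{enumerate}
Then $\LL$ is contained in a tangle of order $j+1$.
\end{lemma}
\begin{proof}
By (ii), no three members of $\LL$ cover $V$.
Call $X$ \emph{open} if $f(X)\le j$ and $X,\co X\notin\LL$. Open sets have order exactly $j$.
If there is no open set, then $\LL$ is a tangle.
Otherwise let $A$ be an inclusion-minimal open set, and let
\[ \T=\LL\cup\{Y\subseteq\co A: f(Y)\le j\}. \]
If three members of $\T$ cover $V$, then one of them is disjoint from $A$. So $A$ is covered by two members of $\LL$, contrary to (ii).
This proves (T2), and (T3) follows by (i).

For (T1), observe that by (ii), a subset of an open set that has order at most $j$ and is not open belongs to $\LL$.
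This applies to subsets of order less than $j$, and to proper subsets of $A$ of order at most $j$.
Let $Y$ be open. We show that $Y$ or $\co Y$ is disjoint from $A$.
The sets $\co A\cap Y$ and $\co A\cap\co Y$ are not both in $\LL$, so by symmetry we may assume that $f(\co A\cap\co Y)\ge j$.
Then $f(A\cap Y)\le j$.
If $A\subseteq Y$, we are done. Otherwise $A\cap Y\in\LL$, and hence neither $Y-A$ nor $A-Y$ is in $\LL$.
Thus $f(Y-A)\ge j$, and posimodularity gives $f(A-Y)\le j$.
So $A-Y$ is not a proper subset of $A$, that is, $Y\cap A=\emptyset$.
\end{proof}

\section{Extending a tangle}\label{sec:extend}
A \emph{description} of a tangle $\T$ of order $j$ is a list of at most $2^{18j}$ boxes such that $\T$ consists of the sets of order less than $j$ lying in these boxes.
In this section we fix a tangle $\T$ of order $j$ with a description, and \emph{efficiently} means in time $2^{O(j)}\gamma n^{O(1)}$.

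A set $P$ is \emph{weak} if it is contained in a member of $\T$.
Let $\rho(P)$ be the least order of such a member, and let $\rho(P)=j$ if $P$ is not weak.
This is the rank function associated with the tangle; see~\cite{RS,GGRW06}.
We can compute $\rho(P)$ efficiently by minimizing $f$ over the intersection of $\bx P\emptyset$ with each box of the description.
For a weak set $P$, define its \emph{closure} by $\cl(P)=\{v:\rho(P+v)=\rho(P)\}$.

\begin{lemma}\label{lem:closure}
If $P$ is weak, then $P\subseteq\cl(P)\in\T$, and $f(Y\cup\cl(P))\le f(Y)$ for all $Y\supseteq P$.
\end{lemma}
\begin{proof}
Let $X\in\T$ contain $P$ and have order $\rho(P)$, and let $Y\supseteq P$.
Then $f(X\cap Y)\ge\rho(P)$, as otherwise $X\cap Y$ would be a member of $\T$ contradicting the definition of $\rho(P)$.
So $f(X\cup Y)\le f(Y)$.
In particular, the possible sets $X$ are closed under union, and the largest of them is $\cl(P)$.
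\end{proof}

A set is \emph{light} if it is weak or has at most one element, and \emph{$c$-light} if it is the union of $c$ light sets.
Both properties are inherited by subsets.
For a light set $P$ that is not weak, we put $\cl(P)=P$. So the closure of a light set is always light.
The depth of the search trees below is bounded by the following observation.
\begin{enumerate}[label=$(\ast)$]
\item If a light set is built from $\emptyset$ by repeatedly adding an element outside the current closure, then it has at most $j+1$ elements.
\end{enumerate}
Indeed, if the final set is weak, then $\rho$ increased at each step, and otherwise it has at most one element.

\begin{lemma}\label{lem:light}
\begin{enumerate}[label=\rm(\roman*)]
\item For $c\le9$, we can efficiently test whether a set $X$ is $c$-light, and if so, partition it into $c$ light sets.
\item If $V$ is not $4$-light, then we can efficiently find a family $\mathcal Q$ of $2^{O(j)}$ sets, none of them weak, such that every $3$-light set is disjoint from some member of $\mathcal Q$.
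\item If $f(X)\le j$ and neither $X$ nor $\co X$ is $3$-light, then $(X,\co X)$ is a titanic cut.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Maintain light sets $P_1,\dots,P_c$, initially empty.
If their closures cover $X$, we are done.
Otherwise pick an uncovered $v\in X$, and branch on adding it to a set $P_s$ for which $P_s+v$ is light.
If $X$ is the union of light sets $X_1,\dots,X_c$, then the branch keeping $P_s\subseteq X_s$ for all $s$ succeeds.
By $(\ast)$, the depth is $O(j+1)$.

(ii) Maintain light sets $P_1,P_2,P_3$ and a set $Q$, all initially empty.
If $Q$ is not weak, put it in $\mathcal Q$ and stop the branch.
Otherwise there is an element $v$ outside the closures of all four sets.
Branch on adding $v$ to $Q$, or to a set $P_s$ for which $P_s+v$ is light.
The depth is again $O(j+1)$.
If $X_1,X_2,X_3$ are light, then some branch keeps $P_s\subseteq X_s$ for all $s$ and keeps $Q$ disjoint from $X_1\cup X_2\cup X_3$.

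(iii) Both sides have at least four elements.
Suppose that $X$ is partitioned into three sets of order less than $f(X)$.
One of them is not in $\T$, so its complement is, and $\co X$ is weak, a contradiction. The same argument applies to $\co X$.
\end{proof}

In the next two proofs we build a \emph{decision tree}.
Its nodes are pairs $(P,Q)$ of disjoint sets, and its root is $(\emptyset,\emptyset)$.
A node is either a leaf, or it \emph{queries} an element $v\notin P\cup Q$ and has children $(P+v,Q)$ and $(P,Q+v)$.
The boxes $\bx PQ$ of the leaves partition $2^V$.
We fix an ordering of $V$, and our rules treat $(P,Q)$ and $(Q,P)$ alike. Hence the reverse of a leaf box is a leaf box.

We first construct one extension when $V$ has no small cover.

\begin{proposition}\label{prop:default}
If $V$ is not $9$-light, then we can efficiently find either a titanic cut, or a description of a tangle $\T'$ of order $j+1$ such that no member of $\T'$ has a $3$-light complement.
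\end{proposition}
\begin{proof}
Let $\mathcal S$ be the family of $3$-light sets of order at most $j$.
Since $V$ is not $4$-light, the members of $\mathcal S$ of order less than $j$ are exactly the members of $\T$.
Let $\sigma(P)$ be the least order of a member of $\mathcal S$ containing $P$, or $j+1$ if there is none.

We can efficiently compute $\sigma(P)$, together with a member of $\mathcal S$ attaining it if $\sigma(P)\le j$.
If $P$ is weak, then $\sigma(P)=\rho(P)$, attained by $\cl(P)$.
Otherwise $\sigma(P)\ge j$. Take $\mathcal Q$ from Lemma~\ref{lem:light}(ii).
For each $Q\in\mathcal Q$ we have $f_{\min}(P,Q)\ge j$ by (T1), because neither $P$ nor $Q$ is weak.
A member of $\mathcal S$ containing $P$ lies in one of the boxes $\bx PQ$, and so it is a minimizer there.
Hence $\sigma(P)=j$ if and only if, for some $Q\in\mathcal Q$, the smallest minimizer in $\bx PQ$ belongs to $\mathcal S$.

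For $\sigma(P)\le j$, let $C(P)=\{v:\sigma(P+v)=\sigma(P)\}$.
We claim that we can efficiently either confirm that $C(P)$ is $3$-light or find a titanic cut.
If $P$ is weak, then $C(P)=\cl(P)$.
Otherwise $\sigma(P)=j$, and $C(P)$ is the union of the members of $\mathcal S$ that attain $\sigma(P+v)$ for $v\in C(P)$.
We form this union one set at a time.
If $X,Y\in\mathcal S$ contain $P$, then $f(X\cap Y)\ge\sigma(P)=j$, and so $f(X\cup Y)\le j$.
As $X\cup Y$ is $6$-light, its complement is not $3$-light.
Thus either $X\cup Y\in\mathcal S$, or Lemma~\ref{lem:light}(iii) gives a titanic cut. This proves the claim.
From now on we assume that no titanic cut is found in this way.

Build a decision tree in which $(P,Q)$ is a leaf if $\sigma(P)=j+1$ or $\sigma(Q)=j+1$.
At any other node, query the first element outside $C(P)\cup C(Q)$, which exists because $V$ is not $6$-light.
The sum $\sigma(P)+\sigma(Q)$ increases along every edge, so the depth is at most $2j+1$.
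List the leaf boxes $\bx PQ$ with $\sigma(Q)=j+1$, and let $\T'$ consist of the sets of order at most $j$ in the listed boxes.

Every leaf box or its reverse is listed, which gives (T1).
By the definition of $\sigma$, no member of $\T'$ has a $3$-light complement, which also gives (T3).
We test (T2) by applying Lemma~\ref{lem:cover} to all triples of listed boxes.
If three members of $\T'$ cover $V$, then one of them is not $3$-light, and Lemma~\ref{lem:light}(iii) gives a titanic cut.
\end{proof}

Next we list all extensions that point to a set with a small cover.
It will be important that we also return the few members of $\T$ on which the completeness of the list depends.

\begin{proposition}\label{prop:list}
Given a $9$-light set $U$ of order at most $j$, we can efficiently find a family $\K\subseteq\T$ of size $2^{O(j)}$, together with descriptions of all tangles of order $j+1$ that contain $\K\cup\{\co U\}$.
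\end{proposition}
\begin{proof}
Partition $U$ into light sets $U_1,\dots,U_9$. For $P\subseteq U$, let
\[ P^+=\bigcup_{s=1}^9\cl(P\cap U_s). \]
Build a decision tree in which $(P,Q)$ is a leaf if $U\subseteq P^+\cup Q^+$, and otherwise queries the first element of $U-(P^+\cup Q^+)$.
By $(\ast)$, applied to the $18$ sets $P\cap U_s$ and $Q\cap U_s$, the depth is at most $18(j+1)$.

Let $\K$ consist of
\begin{itemize}
\item the sets $\cl(P\cap U_s)$, for all leaves $(P,Q)$ and all $s$ such that $P\cap U_s$ is weak, and
\item one member of $\T$ from each leaf box that contains one.
\end{itemize}
The latter are found by intersecting the leaf box with the boxes of the description.
Let $\mathcal B$ be the set of leaf boxes that contain a set of order at most $j$.
Call a tangle of order $j+1$ \emph{wanted} if it contains $\K\cup\{\co U\}$.
We say that a tangle of order $j+1$ \emph{accepts} a box if it contains all sets of order at most $j$ in that box.

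We claim that a wanted tangle $\T'$ accepts a box $\bx PQ\in\mathcal B$ as soon as it contains one set $X$ in it.
By Lemma~\ref{lem:closure}, adding to $X$ the closures of the weak sets $P\cap U_s$, one at a time, never raises the order.
These closures belong to $\T'$, and the remaining sets $P\cap U_s$ are already contained in $X$. So $X\cup P^+\in\T'$.
If the box also contained a set $Y$ with $\co Y\in\T'$, then the same argument for $\bx QP$ would give $\co Y\cup Q^+\in\T'$.
But $X\cup P^+$, $\co Y\cup Q^+$, and $\co U$ cover $V$. This proves the claim.
In particular, a wanted tangle accepts exactly one of $b$ and $\co b$ for each $b\in\mathcal B$, and the accepted boxes form a description of it.

Now let $\mathcal A\subseteq\mathcal B$. We show how to test whether some wanted tangle accepts all boxes of $\mathcal A$.
Mark the boxes of $\mathcal A$, and the boxes that contain $\emptyset$, $\co U$, a member of $\K$, or a singleton of order at most $j$.
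Then, as long as possible, mark a box $c\in\mathcal B$ if there are marked boxes $a,b$ and sets $X\in a$, $Y\in b$, $Z\in c$ of order at most $j$ with $Z\subseteq X\cup Y$.
This condition is tested by applying Lemma~\ref{lem:cover} to $a$, $b$, $\co c$, and the set $V$.
Let $\LL$ be the family of sets of order at most $j$ in marked boxes.

By the claim and induction, a wanted tangle that accepts the boxes of $\mathcal A$ accepts every marked box. So if there is one, then $V\notin\LL$.
Conversely, suppose that $V\notin\LL$.
Conditions (i) and (ii) of Lemma~\ref{lem:loose} hold by construction.
Condition (iii) holds because every leaf box meeting $\T$ contains a member of $\K$, and so $\T\subseteq\LL$.
Hence $\LL$ is contained in a tangle of order $j+1$, which is wanted and accepts the boxes of $\mathcal A$.
So the test amounts to checking that the box containing $V$ is unmarked.

Finally, go through the pairs $\{b,\co b\}$ of boxes in $\mathcal B$, branching on which of the two is accepted, and use the test to discard every partial choice that no wanted tangle realizes.
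At each stage, distinct surviving choices are realized by distinct tangles, so at most $2n$ choices survive by Lemma~\ref{lem:count}.
The complete choices that survive describe exactly the wanted tangles.
\end{proof}

\section{A single-exponential algorithm}\label{sec:single}
We now combine the two ways of extending a tangle.

\begin{proposition}\label{prop:decide}
In time $2^{O(k)}\gamma n^{O(1)}$ we can either decide whether $\bw(f)\le k$ or find a titanic cut.
\end{proposition}
\begin{proof}
We may assume that all singletons have order at most $k$.
An \emph{obstacle} is a family of sets of order at most $k$ that is contained in no tangle of order $k+1$.

We first show that an obstacle contained in a tangle $\T$ can be reduced to an obstacle in $\T$ with at most $n$ members, in time $\gamma$ times a polynomial in $n$ and its size.
Suppose that $X$ and $Y$ are distinct members and $f(X-Y)\le f(X)$.
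Then $X-Y\in\T$, and every tangle of order $k+1$ that contains $X-Y$ and $Y$ also contains $X$.
So uncrossing yields an obstacle in $\T$ with pairwise disjoint members.
We can omit the empty set, since it belongs to every tangle of order $k+1$.

The following procedure $\textsc{Refute}(\T)$ takes a description of a tangle $\T$ of order $j\le k+1$.
It either halts the whole algorithm or returns an obstacle in $\T$ with at most $n$ members.
Lightness refers to $\T$, and whenever a titanic cut is found, we halt and output it.
\begin{enumerate}[label=\rm\arabic*.]
\item If $j=k+1$, halt and report that $\bw(f)>k$.
\item If $V$ is $9$-light, let $\mathcal U=\{V\}$.
Otherwise compute $\T'$ by Proposition~\ref{prop:default} and let $\mathcal U=\textsc{Refute}(\T')$.
In the latter case, if some $U\in\mathcal U$ is not $3$-light, then $(U,\co U)$ is a titanic cut by Lemma~\ref{lem:light}(iii), and we halt.
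\item For each $U\in\mathcal U$, apply Proposition~\ref{prop:list} to obtain $\K_U\subseteq\T$ and a list of tangles of order $j+1$. Call $\textsc{Refute}$ on each listed tangle.
\item Reduce $\bigcup_{U\in\mathcal U}\K_U$ as above and return the result.
\end{enumerate}

We prove correctness by downward induction on $j$.
Step~1 is correct by Theorem~\ref{thm:duality}.
After Step~2, the family $\mathcal U$ is an obstacle consisting of $9$-light sets of order at most $j$.
Suppose that Step~4 is reached and that a tangle $\T^*$ of order $k+1$ contains every $\K_U$.
As $\mathcal U$ is an obstacle, $\co U\in\T^*$ for some $U\in\mathcal U$.
The truncation of $\T^*$ to order $j+1$ contains $\K_U\cup\{\co U\}$, so it was listed in Step~3.
The call on it returned an obstacle contained in $\T^*$, a contradiction.
Thus the union in Step~4 is an obstacle.

We call $\textsc{Refute}$ on the tangle of order $0$.
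If the call returns, then the empty family is an obstacle, and $\bw(f)\le k$ by Theorem~\ref{thm:duality}.

We store the result of each call and never run the procedure twice on the same tangle of the same order.
Two descriptions of tangles of order $j$ represent different tangles if and only if there are a box $a$ of the first and a box $b$ of the second such that $a\cap\co b$ contains a set of order less than $j$.
So equality can be tested in time $2^{O(k)}\gamma n^{O(1)}$.
By Lemma~\ref{lem:count}, the procedure is run at most $2n(k+2)$ times.
Each run makes $O(n^2)$ calls and takes time $2^{O(k)}\gamma n^{O(1)}$ apart from them.
\end{proof}

\begin{theorem}\label{thm:single}
In time $2^{O(k)}\gamma n^{O(1)}$ we can find a branch-decomposition of $f$ of width at most $k$ or determine that $\bw(f)>k$.
\end{theorem}
\begin{proof}
To decide whether $\bw(f)\le k$, apply Proposition~\ref{prop:decide}, and recurse by~\eqref{eq:cut} if it returns a titanic cut.
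The two new instances have at least three elements each and $n+2$ elements together, so $O(n)$ instances arise in total.

Suppose that $\bw(f)\le k$. If $n\le3$, there is only one decomposition.
Otherwise an optimal decomposition has two leaves $u,v$ with a common neighbor, and then $\bw(f\lhd\{u,v\})\le k$.
We find a pair satisfying this inequality by $O(n^2)$ runs of the decision algorithm.
We then decompose $f\lhd\{u,v\}$ recursively and attach $u$ and $v$ to the leaf of the merged element.
\end{proof}

\section{Approximating with few oracle calls}\label{sec:approx}
The goal of this section is the following.

\begin{proposition}\label{prop:approx}
In time $2^{O(k)}\gamma n\log^2n$ we can find a branch-decomposition of $f$ of width at most $5k$ or determine that $\bw(f)>k$.
\end{proposition}

We assume throughout the section that $\bw(f)\le k$.
This is enough, because on an arbitrary input we can report that $\bw(f)>k$ if a step fails, if the time bound is exceeded, or if the output is not a decomposition of width at most $5k$.

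Let $V=\{v_1,\dots,v_n\}$ and $V_i=\{v_1,\dots,v_i\}$. For $X\subseteq V_i$, define
\[ f_i(X)=I(X,V_i-X)=f(X)+f(V_i-X)-f(V_i). \]
This is a connectivity function on $V_i$ that can be evaluated by three oracle calls, and $f_n=2f$.
By~\eqref{eq:I}, restricting a decomposition of $f$ to $V_i$ shows that $\bw(f_i)\le2k$.
By Lemma~\ref{lem:order}, every titanic set of $f_i$ has order at most $4k$.

For $i\ge2$ and $X\subseteq V_{i-1}$, let $\delta_i(X)=f_i(X)-f_{i-1}(X)$.
With $\mu(Y)=f(Y+v_i)-f(Y)$, we have $\delta_i(X)=\mu(V_{i-1}-X)-\mu(V_{i-1})$.
The function $\mu$ is nonincreasing on the subsets of $V-\{v_i\}$, from $f(\{v_i\})$ at the empty set to $-f(\{v_i\})$ at the whole set.
Hence $\delta_i$ is nondecreasing and $0\le\delta_i\le2k$.

We say that $X$ is \emph{affected} at step $i$ if $\delta_i(X)>0$.
If $X$ is not affected, then $f_i$ and $f_{i-1}$ agree on all its subsets. In particular, if such a set is titanic for $f_{i-1}$, then it is titanic for $f_i$.
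The next lemma shows that an insertion is local on average. The sets $B_i$ are used only in the analysis.

\begin{lemma}\label{lem:local}
There are sets $B_2,\dots,B_n\subseteq V$ with $\sum_i\abs{B_i}\le n+24kn\lceil\log n\rceil$ such that every set affected at step $i$ intersects $B_i$.
\end{lemma}
\begin{proof}
Fix a decomposition of $f$ of width at most $k$.
For each $t=0,\dots,\lceil\log n\rceil$, start from this tree, and as long as some component contains more than $2^t$ elements of $V$, delete an edge of it that is balanced with respect to these elements.
Every component created contains more than $2^t/3$ elements, so fewer than $3n/2^t$ edges are deleted.
The components give a partition $\PP_t$ of $V$ into sets of size at most $2^t$.
The complement of a part is a union of displayed sets, one for each deleted edge incident with its component. Therefore
\[ \sum_{Z\in\PP_t}f(Z)\le 6kn/2^t. \]

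Let $Z_{t,i}$ be the part of $\PP_t$ containing $v_i$, and let $t(i)$ be the least $t$ with $\delta_i(V_{i-1}-Z_{t,i})=0$.
It exists because the last partition is $\{V\}$.
Put $B_i=Z_{t(i),i}$. Since $\delta_i$ is nondecreasing, no set disjoint from $B_i$ is affected at step $i$.

For a fixed $Z\in\PP_t$, the numbers $f_i(V_i-Z)=I(V_i-Z,V_i\cap Z)$ are nondecreasing in $i$, and they lie between $0$ and $2f(Z)$ by~\eqref{eq:I}.
They strictly increase at every step $i$ with $v_i\in Z$ and $t(i)=t+1$.
So at most $12kn/2^t$ steps have $t(i)=t+1$, and for each of them $\abs{B_i}\le2^{t+1}$.
The steps with $t(i)=0$ contribute at most $n$ to the sum.
\end{proof}

Let $D=3^{16k+1}$ and $\varepsilon=1/(4D)$. In the next lemma, titanic sets are those of $f_i$.

\begin{lemma}\label{lem:group}
Let $A\subseteq V_i$ with $f_i(A)\le6k$, and let $\PP$ be a partition of $A$ into $m\ge2$ titanic sets.
\begin{enumerate}[label=\rm(\roman*)]
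\item We have $\bw(f_i[\PP])\le10k$.
\item If $m>D$, then in time $2^{O(k)}\gamma m^{O(1)}$ we can find a titanic set $G$ with $\abs G\le\abs A/2$ that is the union of at least two members of $\PP$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The members of $\PP$ have order at most $4k$, and each stays titanic when the others are merged.
By Proposition~\ref{prop:merge}, the function obtained by merging all of them has a decomposition of width at most $4k$.
If $A\ne V_i$, prune all leaves outside $A$ but one, and let that one stand for $V_i-A$.
Every remaining edge has a side of the form $X\cap A$ with $f_i(X)\le4k$, and $f_i(X\cap A)\le 4k+6k$.

(ii) By Theorem~\ref{thm:single}, compute a decomposition of $f_i[\PP]$ of width at most $10k$.
An edge that is balanced with respect to the members of $\PP$ partitions $A$ into two sets.
Each has order at most $10k+6k$ and consists of at least $m/3>3^{16k}$ members of $\PP$.
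Apply Lemma~\ref{lem:coarsen}(ii) to the one with fewer elements of $V$.
Among the at most $3^{16k}$ resulting titanic sets, one contains two members of $\PP$.
\end{proof}

A \emph{hierarchy} on $V_i$ is a rooted tree whose leaves are the elements of $V_i$ and whose internal nodes have at least two children.
We identify a node with the set of leaves below it, and write $d(A)$ for the number of children of a node $A$.
To \emph{dissolve} an internal non-root node is to delete it and give its children to its parent.
A node $A$ is \emph{good} if it is titanic for $f_i$, $d(A)\le D$, and every child of $A$ has size at most $(1-\varepsilon)\abs A$.
Leaves are always good.
A hierarchy in which all nodes are good has depth $O(D\log n)$.

\begin{lemma}\label{lem:hierarchy}
In time $2^{O(k)}\gamma n\log^2n$ we can compute a hierarchy on $V_n$ in which all nodes are good.
\end{lemma}
\begin{proof}
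We compute such a hierarchy on $V_i$ for $i=1,\dots,n$, starting from a single leaf.
Step $i$ uses two procedures. Both are applied to a node $A$ whose proper descendants are good with respect to $f_i$, and both preserve this property.

\begin{description}
\item[$\textsc{Reduce}(A)$,] for $f_i(A)\le6k$.
While $d(A)>D$, apply Lemma~\ref{lem:group}(ii) to the children of $A$, insert the resulting set $G$ as a new node between $A$ and the children contained in $G$, and call $\textsc{Repair}(G)$.
We call such an insertion a \emph{grouping}.
\item[$\textsc{Repair}(A)$,] for titanic $A$.
Call $\textsc{Reduce}(A)$.
If $A$ now has a child $H$ with $\abs H>(1-\varepsilon)\abs A$, dissolve $H$ and call $\textsc{Reduce}(A)$ again.
\end{description}

By induction on $\abs A$, both procedures terminate and $\textsc{Repair}(A)$ makes $A$ good.
Indeed, each grouping lowers $d(A)$, and the node $H$ is not a leaf since $\abs A\ge2$.
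The children of $H$ have size at most $(1-\varepsilon)\abs H$, its siblings have size less than $\varepsilon\abs A$, and children created by groupings have size at most $\abs A/2$.

Step $i$ proceeds as follows.
\begin{enumerate}[label=\rm\arabic*.]
\item Find the affected nodes by a search from the root. As $\delta_i$ is nondecreasing, it suffices to evaluate it at the root and at the children of affected nodes.
\item Create a new root $V_i$ with children $V_{i-1}$ and $\{v_i\}$.
\item For each affected internal node $A$, taking children before parents, call $\textsc{Reduce}(A)$ and then dissolve $A$.
\item Call $\textsc{Repair}(V_i)$.
\end{enumerate}
An affected node was titanic for $f_{i-1}$, so its order in $f_i$ is at most $4k+2k$.
Unaffected nodes remain good, and nodes created by groupings are repaired at once.
Hence the procedures are always applied under their stated conditions, and at the end of the step all nodes are good.

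No node ever has more than $D^2$ children.
Indeed, each of the at most $D$ children of an affected node is replaced by at most $D$ nodes, the new root gets at most $D+1$ children, dissolving $H$ leaves fewer than $2D$, and a node created by a grouping has fewer children than its parent had.
So each grouping takes time $2^{O(k)}\gamma$.

By Lemma~\ref{lem:local}, every node affected at step $i$ lies on a path from a leaf in $B_i$ to the root.
So the total number of affected nodes is $O(D\log n\sum_i\abs{B_i})=2^{O(k)}n\log^2n$.
Apart from the groupings, we spend time $2^{O(k)}\gamma$ for each affected node and for each step.

It remains to bound the number $N$ of groupings. Following~\cite{Kdyn}, we use the potential
\[ \Phi=\sum_{A\text{ internal}}(d(A)-1)\log\abs A, \]
which is initially $0$ and always nonnegative.
Creating a new root adds at most $\log n$.
A grouping of $s\ge2$ children of $A$ into $G$ subtracts $(s-1)\log(\abs A/\abs G)\ge1$.
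Dissolving a node $A$ with parent $A'$ adds $(d(A)-1)\log(\abs{A'}/\abs A)$.
Inside $\textsc{Repair}$, this is at most $D\log\frac1{1-\varepsilon}\le2D\varepsilon=\frac12$, and $\textsc{Repair}$ is called at most $N+n$ times.
When an affected node $A$ is dissolved in item~3, we have $d(A)\le D$, and $A'$ is the parent that $A$ had after item~2.
The terms $\log(\abs{A'}/\abs A)$ telescope along each path from a leaf to the root, so item~3 of step $i$ adds at most $D\abs{B_i}\log n$ in this way.
Altogether,
\[ 0\le n\log n-N+\frac{N+n}2+D\log n\sum_i\abs{B_i}, \]
and so $N\le2^{O(k)}n\log^2n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Compute the hierarchy of Lemma~\ref{lem:hierarchy}.
Let $A$ be an internal node and $\PP$ its set of children.
Since $f_n=2f$, Lemma~\ref{lem:group}(i) gives $\bw(f[\PP])\le5k$.
The function $f[\PP]$ has at most $D+1$ elements, so Theorem~\ref{thm:single} finds a decomposition of it of width at most $5k$ in time $2^{O(k)}\gamma$.
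Gluing these fewer than $n$ decompositions along the edges of the hierarchy gives a decomposition of $f$ of width at most $5k$.
\end{proof}

\section{Algorithm}\label{sec:algorithm}
It remains to turn an approximate decomposition into an exact one.
We follow the recursion of Korhonen and Oum \cite[Propositions~4.1 and~5.1]{KO}, using Theorem~\ref{thm:single} in the base case and the following faster test for titanic sets.

\begin{lemma}\label{lem:fasttest}
Given a branch-decomposition of $f$ of width at most $\ell$ and a nonempty set $A$ of order at most $\ell$, we can test in time $2^{O(\ell)}\gamma n$ whether $A$ is titanic, and find a violating partition if it is not.
\end{lemma}
\begin{proof}
Subdivide an edge of the decomposition and take the new node as the root.
For a node $x$, let $A_x$ be the set of elements of $A$ below $x$. Then $f(A_x)\le2\ell$.
Going up from the leaves, we partition each $A_x$ into at most $9^\ell$ titanic sets.
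At an internal node, the partitions of the two children together form a partition into at most $2\cdot9^\ell$ titanic sets, and we apply Lemma~\ref{lem:coarsen}(ii) in time $2^{O(\ell)}\gamma$.
At the root, we finish with Lemma~\ref{lem:coarsen}(i).
\end{proof}

\begin{proposition}\label{prop:exact}
Given a branch-decomposition of $f$ of width at most $\ell$, where $\ell\ge k$, we can find one of width at most $k$ or determine that $\bw(f)>k$ in time $2^{O(\ell)}\gamma n\log n$.
\end{proposition}
\begin{proof}
We describe a recursive algorithm. Let $m$ be the number of elements of the current instance.
If $m\le3^{\ell+2}$, then Theorem~\ref{thm:single} solves it in time $2^{O(\ell)}\gamma$.

Otherwise, start with the bipartition given by a balanced edge of the decomposition.
As long as Lemma~\ref{lem:fasttest} finds a violating partition of one of the two sides, replace that side by the largest of its three parts and move the other two parts to the other side.
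Each round lowers the order, so there are at most $\ell$ rounds.
Thus in time $2^{O(\ell)}\gamma m$ we find a titanic cut $(A,\co A)$ whose sides have at least $m/3^{\ell+1}>3$ elements each.
By Proposition~\ref{prop:merge}, we obtain decompositions of width at most $\ell$ of $f\lhd A$ and $f\lhd\co A$.
We solve both instances recursively and combine the answers by~\eqref{eq:cut}.

Each new instance has at most $m-m/3^{\ell+1}+1\le(1-2\cdot3^{-\ell-2})m$ elements, so the recursion has depth $O(3^\ell\log n)$.
Splitting preserves the sum of $m-2$ over the instances, so the instances at any one level have $O(n)$ elements in total.
The time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:approx}, and then Proposition~\ref{prop:exact} with $\ell=5k$.
\end{proof}

\section{Lower bound for matroids given by the rank oracle}\label{sec:lower}
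Hiding circuit-hyperplanes in a uniform matroid is a classical source of oracle lower bounds; see Jensen and Korte~\cite{JK}.
To obtain the product of a factor exponential in $k$ and a factor nearly linear in $n$, we combine it with the rank method of communication complexity~\cite{MS}.
Communication arguments were used for matroid oracles before, for instance by Harvey~\cite{Harvey}.

Let $k\ge3$ and $\abs E=3k+2$.
Let $\mathcal H$ be a family of $(k+1)$-element subsets of $E$, any two of which share at most $k-1$ elements.
It is standard~\cite{Oxley} that there is a sparse paving matroid $M(\mathcal H)$ on $E$ in which the members of $\mathcal H$ have rank $k$ and every other set $X$ has rank $\min\{\abs X,k+1\}$.

\begin{lemma}\label{lem:gadget}
The matroid $M(\mathcal H)$ has branch-width at most $k$ if and only if $\mathcal H$ has two disjoint members.
\end{lemma}
\begin{proof}
Two disjoint members and the remaining $k$ elements partition $E$ into three sets of rank $k$.
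Since $\lambda(X)\le r(X)$, any decomposition displaying these three sets has width at most $k$.

Conversely, a decomposition of width at most $k$ has a node whose three branches each contain at most $\abs E/2$ elements.
If $\abs X\le\abs E/2$, then $\abs{E-X}>k+1$, and so $\lambda(X)=r(X)$.
Hence each of the three sets has at most $k$ elements or belongs to $\mathcal H$.
As $\abs E=3k+2$, at least two of them belong to $\mathcal H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $E$ consist of $\{1,\dots,k+1\}\times\{0,1\}$ and $k$ further elements.
Let $W$ be the set of vectors $z\in\{0,1\}^{k+1}$ of even weight with $z_1=z_2=0$, and let $m=\abs W=2^{k-2}$.
For $z\in W$, put
\[ S_z=\{(p,z_p):1\le p\le k+1\},\qquad R_z=\{(p,1-z_p):1\le p\le k+1\}. \]
Distinct vectors in $W$ have Hamming distance between $2$ and $k-1$.
So any two of these $2m$ sets share at most $k-1$ elements, and the only disjoint pairs are the pairs $S_z,R_z$.
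For $x,y\subseteq W$, let $M_{x,y}=M(\{S_z:z\in x\}\cup\{R_z:z\in y\})$.
By Lemma~\ref{lem:gadget}, this matroid has branch-width at most $k$ if and only if $x\cap y\ne\emptyset$.

For $t$-tuples $\mathbf x=(x_1,\dots,x_t)$ and $\mathbf y=(y_1,\dots,y_t)$ of subsets of $W$, let $M_{\mathbf x,\mathbf y}$ be the direct sum of $M_{x_1,y_1},\dots,M_{x_t,y_t}$ and $n-t(3k+2)$ loops.
The branch-width of a direct sum is the maximum over its summands.
Let $F$ be the matrix whose $(\mathbf x,\mathbf y)$-entry is $1$ if $M_{\mathbf x,\mathbf y}$ has branch-width at most $k$, and $0$ otherwise.
Then $F$ is the $t$-th Kronecker power of $J-\Delta$, where $J$ is the all-ones matrix and $\Delta$ is the disjointness matrix of the subsets of $W$.
The matrix $\Delta$ is the $m$-th Kronecker power of $\bigl(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\bigr)$, so it is nonsingular.
Hence $F$ has real rank at least $(2^m-1)^t\ge2^{mt/2}$.

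The rank of a set $X$ in $M_{\mathbf x,\mathbf y}$ has the form $r_0(X)-\alpha(\mathbf x,X)-\beta(\mathbf y,X)$.
Here $r_0$ is the rank function when all $x_s$ and $y_s$ are empty, and $\alpha,\beta\in\{0,\dots,t\}$ count the summands on which $X$ restricts to one of the chosen sets $S_z$ or $R_z$, respectively.
Consider a deterministic algorithm that makes at most $q$ calls, and record the pair $(\alpha,\beta)$ for each call.
There are at most $(t+1)^{2q}$ complete records.
A record determines all queries and the output, and the inputs $(\mathbf x,\mathbf y)$ producing it form a product set.
Thus $F$ is a sum of at most $(t+1)^{2q}$ matrices of rank one.
It follows that $q\ge mt/(4\log(t+1))$, as claimed.

Finally, all these matroids have rank $t(k+1)$, so one evaluation of $\lambda$ can be simulated by two calls to the rank oracle.
This gives the statement for connectivity functions.
\end{proof}

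\section{Concluding Remarks}\label{sec:conclusion}
Theorems~\ref{thm:main} and~\ref{thm:lower} leave two gaps.
The first is the constant in the exponent. Ours is large, and we have made no attempt to reduce it.
The second is a factor of $\log^3n$ for fixed $k$.

\begin{problem}
Can a branch-decomposition of width at most $k$ be found, if one exists, with $2^{O(k)}n$ oracle calls?
\end{problem}

Our arguments rely on the duality between branch-width and tangles, and on the fact that there are few tangles.
They do not apply to the path-width of a connectivity function, whose fixed-parameter tractability was asked about in~\cite{KO}.
Nor do they give an exact algorithm for tree-width, for which the best bound in $k$ that we know of is the $2^{O(k^2)}n^{O(1)}$ of Korhonen and Lokshtanov~\cite{KL}.
It would be interesting to know whether tree-width, like branch-width, can be computed in time $2^{O(k)}n^{O(1)}$.

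\end{document}
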